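\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\qlo}{q_{\rm lo}}
\newcommand{\qhi}{q_{\rm hi}}
\newcommand{\qres}{q_{\rm res}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Inertial manifolds of dimension $O(L\log L)$\\ for the Kuramoto--Sivashinsky equation}
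\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Kuramoto--Sivashinsky equation with period $L$ and ask for the lowest dimension of an inertial manifold. At least $L/\pi-2$ dimensions are necessary, and computations suggest linear growth, whereas earlier constructions require a higher power of $L$. We prove that there is an inertial manifold which is a Lipschitz graph over the first $O(L\log L)$ Fourier modes. In particular, the lowest dimension grows with exponent exactly one. No spectral gap condition is used, and the relevant gap tends to zero as $L\to\infty$. The proof uses an energy method with a time-dependent modulation, loosely analogous to one developed for KdV--Burgers fronts, but with the modulation varying in space.
\end{abstract}

\section{Introduction}\label{sec:intro}

We consider the long-time dynamics of the Kuramoto--Sivashinsky (KS) equation, a model for unstable flame fronts and falling liquid films:
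\begin{equation}\label{e:KS}
u_t+uu_x+u_{xx}+u_{xxxx}=0.
\end{equation}
The unknown $u=u(x,t)$ is real, and it is subject to
\begin{equation}\label{e:BC}
u(x+L,t)=u(x,t),\qquad \int_0^L u(x,t)\,dx=0.
\end{equation}
The period $L\geq2\pi$ is the only parameter. We often write $u=h_x$, where the height $h$ is periodic and solves $h_t+\frac12h_x^2+h_{xx}+h_{xxxx}=0$.

We take the following facts from \cite{CEES,Goodman,Temam}. Equations \eqref{e:KS} and \eqref{e:BC} generate a smoothing semiflow on the mean-zero functions in $L^2$, and this semiflow has a global attractor $\cA$. The set $\cA$ is the union of the bounded complete orbits. It is compact in every $H^s$, and it attracts bounded sets in every $H^s$.

An \emph{inertial manifold} \cite{FST} is a finite-dimensional Lipschitz manifold that is positively invariant, contains $\cA$, and attracts every solution exponentially. It reduces \eqref{e:KS} to finitely many ordinary differential equations. Let $d(L)$ be the lowest dimension of such a manifold. Since $\cA$ contains the unstable manifold of $u=0$,
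\begin{equation}\label{e:lower}
d(L)\geq L/\pi-2.
\end{equation}
Computations of Lyapunov vectors suggest that $d(L)$ is proportional to $L$ \cite{Yang,Takeuchi}. See also \cite{Ding}, and \cite{Vinograd} for a recent heuristic model.

The problem of estimating $d(L)$ is as old as the notion itself. Foias, Nicolaenko, Sell and Temam \cite{FNST} obtained the dimension $O(L^{7/2})$ for odd solutions. Temam and Wang \cite{TW} obtained $O(L^{1.64}(\log L)^{0.2})$ without symmetry. See also \cite{CFNT,JRT}. Such estimates take the radius of an absorbing ball in $L^2$ as input, and they improve along with it. That radius has been reduced from $O(L^{8/5})$ \cite{CEES} to $O(L^{3/2})$ and $o(L^{3/2})$ \cite{BG,GO}, and recently to $O(L^{5/6})$ \cite{IKX}. For time averages, see \cite{Otto,GJO}.

There is a second obstacle, which better bounds on solutions do not remove. The usual constructions control the nonlinearity by a gap in the spectrum of $\partial_x^4+\partial_x^2$. Near the wave number $k\gg1$, which corresponds to the dimension $kL/\pi$, the gap is about $8\pi k^3/L$. It does not reach order one until the dimension is of order $L^{4/3}$. To come close to \eqref{e:lower}, one must separate modes whose decay rates differ by far less than the advection that couples them.

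In Section \ref{s:general} we do this for real scalar equations of fourth order. We construct inertial manifolds under a condition on $k$ in which the period enters only through a logarithm. In Section \ref{s:KS} we apply the result to \eqref{e:KS} and prove that
\begin{equation}\label{e:main}
d(L)\leq CL\log L,\qquad\text{and hence}\qquad \lim_{L\to\infty}\frac{\log d(L)}{\log L}=1.
\end{equation}
This determines the growth exponent of $d(L)$. We do not prove that $d(L)=O(L)$.

\paragraph{Modulated energy method without a spectral gap.}
Bronski, Clifton and Hur \cite{BCH}, building on \cite{BBHY}, prove that a KdV--Burgers front in a narrow channel attracts perturbations of any size. In a fixed frame, advection makes the time derivative of the energy indefinite. They translate the front by $x_0(t)$, and let $x_0$ solve an auxiliary equation chosen so that this derivative becomes a quadratic form of one sign. The argument requires a Schr\"odinger operator to have one negative eigenvalue, matching the one-dimensional family of fronts.

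We use a loosely analogous modulation for the difference $w$ of two arbitrary height functions. A single shift cannot compensate for the advection all along a long interval. We therefore let the shift depend on $x$, modulate the amplitude as well, and write
\[
w(x,t)=\alpha(x,t)\,v(y,t),\qquad y=x-x_0(x,t).
\]
For $k=2\pi(n+\frac14)/L$, our energy is
\[
\cE=\int_0^L(v_y^2-k^2v^2)\,dy.
\]
Here the Schr\"odinger form is the energy itself, rather than its dissipation. It has $2n+1$ negative directions, and these give the dimension of the manifold. We choose $\alpha$ and $x_0$ so that $Z=\alpha e^{ik(x-x_0)}$ solves the same linear equation as $w$. All the indefinite terms in $d\cE/dt$ then cancel exactly, and what remains is a negative form in $v_{yy}+k^2v$. No term has to be compared with the spectral gap. The main task is to show that such a modulation exists for all time, although the coefficients are known only to be bounded.

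Several ingredients have precedents. Moving translations were used for the KS equation in \cite{CEES,Goodman} to obtain absorbing balls. Cones defined by an unmodulated form of this kind are the spectral barriers of \cite{CFNT}. Decay rates that depend on the solution occur in the spatial averaging of Mallet-Paret and Sell \cite{MPS}. Changes of unknown were used to restore a gap condition for second-order equations by Vukadinovic \cite{Vuk} and by Kostianko and Zelik \cite{KZ}. For scalar second-order equations, counting zeros gives Floquet bundles and invariant graphs with no gap condition \cite{Brunovsky,CLM}. The number of zeros is not monotone at fourth order, and $\cE$ takes its place. Finally, our estimate for $Z$ is modeled on the similarity principle of Bers and Vekua \cite{Vekua}.

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line.

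\section{Inertial manifolds without a spectral gap}\label{s:general}

We construct invariant graphs for real $L$-periodic solutions of
\begin{equation}\label{e:general}
h_t+h_{xxxx}+F(h,h_x,h_{xx},h_{xxx})=0.
\end{equation}

\begin{hyp}[Bounded nonlinearity]\label{hyp:1}
The function $F=F(z_0,z_1,z_2,z_3)$ is real and smooth, and it is bounded together with each of its derivatives. We set $M_j=\sup|\partial F/\partial z_j|$.
\end{hyp}

The nonlinearity is then globally Lipschitz from $H^3$ to $L^2$. By Duhamel's formula and parabolic regularity, \eqref{e:general} generates a continuous semiflow $\Phi_t$ on $H^1$. Solutions are smooth for $t>0$, and up to $t=0$ if the data are smooth. Let $P$ be the projection onto trigonometric polynomials of degree at most $n$, and let $P^\perp=I-P$.

\begin{theorem}[Invariant graph]\label{t:general}
There is an absolute constant $c_0>0$ with the following property. Assume Hypothesis \ref{hyp:1}, let $n\geq1$ and $k=2\pi(n+\frac14)/L$, and suppose that
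\begin{equation}\label{e:condition}
\sum_{j=0}^3M_jk^{j-4}\leq c_0\,(\log(kL))^{-3/2}.
\end{equation}
Then there is a Lipschitz map $\Gamma:PH^1\to P^\perp H^1$, with range bounded in $H^{7/2}$, whose graph $\cG$ has these properties:
\begin{itemize}
\item[\rm(i)] $\Phi_t\cG=\cG$ for all $t\geq0$.
\item[\rm(ii)] $\cG$ contains every complete orbit along which $P^\perp h$ is bounded in $H^1$.
\item[\rm(iii)] For each $h_0\in H^1$ there is $\tilde h_0\in\cG$ such that
\[
\|\Phi_th_0-\Phi_t\tilde h_0\|_{H^1}\leq K(1+\|h_0\|_{H^1})\,e^{-k^4t/2}\quad\text{for $t\geq0$},
\]
where $K$ does not depend on $h_0$.
\end{itemize}
If $F$ does not depend on $z_0$, then $\Gamma(p)$ does not depend on the mean of $p$.
\end{theorem}

Note that \eqref{e:condition} always holds for large $n$. This includes the case $M_3L\gg1$, in which the spectral gap is smaller than $M_3k^3$ for every $n$.

The proof has three steps:
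\begin{itemize}
\item Step 1: a modulation exists for every pair of solutions.
\item Step 2: differences of solutions obey a cone estimate and a squeezing estimate.
\item Step 3: the sets $\Phi_T(PH^1)$ are graphs, and they converge to $\cG$ as $T\to\infty$.
\end{itemize}
Step 1 is a continuity argument. It rests on an energy inequality, Proposition \ref{p:energy}, and an a priori estimate, Proposition \ref{p:apriori}. Step 2 uses the energy inequality again. Step 3 is Hadamard's graph transform.

We first fix the setting. Rescale $(x,t)$ to $(kx,k^4t)$, so that the period becomes
\[
\ell=kL=2\pi(n+\tfrac14),\qquad\text{with}\quad e^{i\ell}=i\quad\text{and}\quad\log\ell>2.
\]
The difference of two solutions that are smooth for $0\leq t\leq T$ satisfies
\begin{equation}\label{e:linear}
w_t+\cP w=0,\qquad \cP=\partial_x^4+\sum_{j=0}^3a_j(x,t)\partial_x^j,\qquad
\sum_{j=0}^3\sup|a_j|\leq\eta:=\frac{c_0}{(\log\ell)^{3/2}}.
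\end{equation}
The $a_j$ are real, smooth and $\ell$-periodic, and we use nothing else about them. We extend them by zero for $t\notin[0,T]$. Solutions of \eqref{e:linear} are understood to be continuous in $t$ with values in $C^\infty$, and smooth for $t\neq0,T$.

A function with $Z(x+\ell)=iZ(x)$ is a sum of modes $e^{i\xi x}$ with $\xi\in\Xi:=1+(2\pi/\ell)\mathbb Z$. Since $e^{i\xi\ell}=i$ on $\Xi$, distinct elements of $\Xi$ have distinct absolute values. Let $\cZ$ be the space of complex solutions of \eqref{e:linear}, defined for all $t\in\R$, such that
\begin{gather*}
Z(x+\ell,t)=iZ(x,t),\\
\text{$Z(\cdot,0)$ has only modes $|\xi|\leq1$},\qquad \text{$Z(\cdot,T)$ has only modes $|\xi|\geq1$}.
\end{gather*}
Such a solution is determined by $Z(\cdot,0)$. If $N$ elements of $\Xi$ satisfy $|\xi|\leq1$, then $N-1$ satisfy $|\xi|<1$. Thus $\cZ$ is the kernel of an $(N-1)\times N$ matrix. Outside $[0,T]$ each mode evolves by $e^{-\xi^4t}$. Hence for each $Z\in\cZ$ there are $c_\pm\in\mathbb C$ with
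\begin{equation}\label{e:ends}
e^tZ(\cdot,t)\to c_\pm e^{ix}\quad\text{in $C^\infty$ as $t\to\pm\infty$}.
\end{equation}

We call $Z\in\cZ$ a \emph{frame} if the Wronskian $\omega:=\im(\bar ZZ_x)$ is positive everywhere and the phase in $Z=|Z|e^{i\Theta}$ satisfies
\begin{equation}\label{e:phase}
\Theta(x+\ell,t)=\Theta(x,t)+\ell.
\end{equation}
Then $\Theta_x=\omega/|Z|^2>0$, and $y=\Theta(x,t)$ is our modulated coordinate. For a frame, $c_\pm\neq0$. Indeed, a single mode dominates $Z$ in each of the limits $t\to\pm\infty$, and \eqref{e:phase} forces it to be $\xi=1$.

Given a frame, there are unique real $\ell$-periodic functions $\beta$ and $\gamma$ such that
\[
\cR Z=0,\qquad \cR:=\partial_x^2+\beta\partial_x+\gamma.
\]
They are $\beta=-\omega_x/\omega$ and $\gamma=\im(\bar Z_xZ_{xx})/\omega$. We measure the size of the frame by
\[
[Z]:=\sup_{x,t}\big(|\beta|+|\beta_x|+|\gamma-1|+|\gamma_x|\big).
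\]
When the $a_j$ vanish, $Z=e^{ix-t}$ is a frame with $[Z]=0$.

\begin{proposition}[Modulated energy]\label{p:energy}
There is an absolute constant $\eps_0\in(0,1)$ such that the following holds for every frame with $\eta+[Z]\leq\eps_0$. Let $w$ be a real solution of \eqref{e:linear} on some time interval, with period $\ell$ or $4\ell$. Integrating over that period, set
\[
\cE_t(w):=\int(w_x^2-\gamma w^2)\frac{dx}\omega=-\int w\,\cR w\,\frac{dx}{\omega}.
\]
Then
\begin{equation}\label{e:energy}
\frac{d}{dt}\cE_t(w)\leq-\int\big((\cR w)_x^2+(\cR w)^2\big)\frac{dx}\omega .
\end{equation}
Moreover, $\sigma(t):=\exp\big(-\frac1\ell\int_0^\ell\log\omega\,dx\big)$ satisfies
\begin{equation}\label{e:sigma}
e^{-\ell}\leq\sigma\omega\leq e^{\ell}\quad\text{and}\quad 1\leq\sigma'/\sigma\leq3.
\end{equation}
\end{proposition}

\begin{proof}
Divide $\cP$ by $\cR$ on the right:
\[
\cP=\cB\cR+A\partial_x+B,\qquad \cB=\partial_x^2+b_1\partial_x+b_0.
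\]
Comparing coefficients gives
\begin{align*}
b_1&=a_3-\beta, & A&=a_1-\beta_{xx}-2\gamma_x-b_1(\beta_x+\gamma)-b_0\beta,\\
b_0&=a_2-2\beta_x-\gamma-b_1\beta, & B&=a_0-\gamma_{xx}-b_1\gamma_x-b_0\gamma.
\end{align*}
In particular, $|b_1|+|b_0+1|\leq C\eps_0$. Since $\cR Z=0$, we have $Z_t+AZ_x+BZ=0$. As $A$ and $B$ are real, this amounts to the modulation equations
\begin{equation}\label{e:modulation}
\Theta_t+A\Theta_x=0,\qquad |Z|_t+A|Z|_x+B|Z|=0.
\end{equation}

Write $w=|Z|\,v(\Theta,t)$ and $g=\cR w$. By \eqref{e:phase}, $v$ has the same period as $w$. By \eqref{e:modulation},
\[
|Z|v_t=w_t+Aw_x+Bw=-\cB g.
\]
Also $g=|Z|\Theta_x^2(v_{yy}+v)$, because both sides are second-order operators in $w$ with leading coefficient one that annihilate $Z$ and $\bar Z$. Using $dy=\Theta_xdx$ and $|Z|^2\Theta_x=\omega$, we find $\cE_t(w)=\int(v_y^2-v^2)\,dy$. Therefore
\begin{align*}
\frac12\frac{d}{dt}\cE_t(w)&=-\int(v_{yy}+v)v_t\,dy=\int g\,\cB g\,\frac{dx}\omega\\
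&=\int\big(-g_x^2+(b_1-\beta)gg_x+b_0g^2\big)\frac{dx}\omega,
\end{align*}
where we used $(1/\omega)_x=\beta/\omega$. For small $\eps_0$ this gives \eqref{e:energy}.

The first part of \eqref{e:sigma} follows from $|(\log\omega)_x|=|\beta|\leq1$. For the second, the equations $Z_t=-AZ_x-BZ$ and $\cR Z=0$ give $-\omega_t/\omega=2B+A_x-\beta A$. Average this over a period. The terms $A_x$ and $\gamma_{xx}$ drop out, and $\beta\beta_{xx}$ has the same mean as $-\beta_x^2$. Every remaining term is $O(\eps_0)$, except for $-2b_0\gamma=2+O(\eps_0)$. Hence $\sigma'/\sigma=2+O(\eps_0)$.
\end{proof}

A frame need not be close to a plane wave. Scattering between the wave numbers $1$ and $-1$ accumulates over a long period, and it can make $\re Z$ and $\im Z$ nearly parallel. We therefore estimate each real combination of the two separately, relative to its own local size.

\begin{proposition}[A priori estimate]\label{p:apriori}
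There are absolute constants $\eps_1,C_1>0$ such that every frame with $(\eta+[Z]^2)\log\ell\leq\eps_1$ satisfies $[Z]\leq C_1\eta\log\ell$.
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the supremum over $(x,t)\in\R^2$, and $D=-i\partial_x$. Fix $\lambda\in\mathbb C\setminus\{0\}$ and set
\begin{equation}\label{e:f}
W=\re(\lambda Z),\qquad f=W_x+iW,\qquad q=\frac{W_{xx}+W}{f}.
\end{equation}
These functions are $4\ell$-periodic, and $f$ never vanishes because $\omega>0$. We have $f_x=(i+q)f$. From $\cR W=0$,
\begin{equation}\label{e:qbeta}
\begin{aligned}
qf&=-\beta W_x-(\gamma-1)W,\\
(q_x+(i+q)q)f&=-\beta_xW_x-\gamma_xW-\beta W_{xx}-(\gamma-1)W_x.
\end{aligned}
\end{equation}
Thus, for small $\eps_1$,
\[
\delta:=\|q\|+\|q_x\|\leq C[Z]\leq1,\qquad |\partial_x^jW|\leq C|f|\quad\text{for $j\leq3$}.
\]
At any given point, $\lambda$ can be chosen so that $(W,W_x)$ equals $(1,0)$, or so that it equals $(0,1)$. By \eqref{e:qbeta}, it therefore suffices to prove that $\delta\leq C\eta\log\ell$ for every $\lambda$.

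The function $q$ has mean zero. Indeed, $\int_0^{4\ell}f_x/f\,dx$ and $4\ell i$ both lie in $2\pi i\mathbb Z$. So $\int_0^{4\ell}q\,dx$ is constant in time, and it tends to zero by \eqref{e:ends}.

\emph{The equation for $q$.} Put $\varphi=-f^{-1}\sum_ja_j\partial_x^jW$, so that $\|\varphi\|\leq C\eta$. Then $f_t+f_{xxxx}=(\partial_x+i)(\varphi f)$. With $p=i+q$,
\[
f_{xxxx}/f=p^4+6p^2p_x+3p_x^2+4pp_{xx}+p_{xxx}.
\]
Since $q_t=(f_t/f)_x$, we obtain
\begin{equation}\label{e:q}
q_t+m(D)q=\partial_xG_1+\partial_x^2G_2,\qquad m(\xi)=(1+\xi)^4-1,
\end{equation}
where
\begin{align*}
G_1&=(2i+q)\varphi+6q^2-12iqq_x+q_x^2-4iq^3-6q^2q_x-q^4,\\
G_2&=\varphi-4qq_x.
\end{align*}
In particular, $\|G_1\|+\|G_2\|\leq C(\eta+\delta^2)$. The real zeros of $m$ are $0$ and $-2$, and both are simple.

\emph{Frequencies away from $-2$.} Fix a real, even, smooth $\chi$ that equals $1$ on $[-\frac14,\frac14]$ and is supported in $[-\frac12,\frac12]$. For $\mu\in2^{\mathbb Z}$ let
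\[
\psi_\mu(\xi)=\big(\chi(\xi/\mu)-\chi(2\xi/\mu)\big)\big(1-\chi(\xi+2)\big),\qquad q_\mu=\psi_\mu(D)q.
\]
Since $q$ has mean zero, $q=\qlo+\qhi+\qres$, where
\[
\qlo=\chi(D)q=\sum_{\mu\leq1}q_\mu,\qquad \qhi=\sum_{\mu>1}q_\mu,\qquad \qres=\chi(D+2)q.
\]
By periodicity $q_\mu=0$ for $\mu<\pi/\ell$. So the first sum has at most $C\log\ell$ terms.

On the support of $\psi_\mu$, $|m|$ is comparable to $\mu+\mu^4$. Split $\psi_\mu$ into two smooth pieces $\psi_\mu^\pm$ according to the sign of $m$. As $q$ is bounded for all time, \eqref{e:q} gives
\[
\psi_\mu^\pm(D)q(t)=\pm\int_0^\infty e^{-s|m(D)|}\psi_\mu^\pm(D)(\partial_xG_1+\partial_x^2G_2)(t\mp s)\,ds.
\]
Cut off $e^{-s|m(\xi)|}$ smoothly to a slightly larger set than the support of $\psi_\mu^\pm$. As a function of $\xi/\mu$, the result is supported in a fixed interval and has $C^2$ norm at most $Ce^{-cs(\mu+\mu^4)}$. The $L^1$ norm of its kernel obeys the same bound. Together with Bernstein's inequality, this yields
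\begin{equation}\label{e:block}
\|q_\mu\|\leq C\frac{\mu+\mu^2}{\mu+\mu^4}\big(\|\psi_\mu(D)G_1\|+\|\psi_\mu(D)G_2\|\big),\qquad \|\partial_xq_\mu\|\leq C\mu\|q_\mu\|.
\end{equation}
Let $\delta_*=\max_{\mu\leq1}\|q_\mu\|$. The operators $\psi_\mu(D)$ are uniformly bounded on $L^\infty$, so summation gives
\begin{equation}\label{e:crude}
\delta_*+\|\partial_x\qlo\|+\|\qhi\|+\|\partial_x\qhi\|\leq C(\eta+\delta^2),\qquad \|\qlo\|\leq C\delta_*\log\ell.
\end{equation}

We improve the bound on $\delta_*$. Let $\mu\leq1$, and insert the decomposition of $q$ into the quadratic terms of $G_1$ and $G_2$. By \eqref{e:crude}, products containing $\qhi$, $\partial_x\qhi$ or $\partial_x\qlo$ are $O(\eta+\delta^3)$. The remaining products that contain $\qres$ or $\partial_x\qres$ have frequencies at most $-1$, and $\psi_\mu(D)$ annihilates them. Only $6\qlo^2$ is left.

Now $\psi_\mu(D)(q_\nu q_{\nu'})$, with $\nu'\leq\nu\leq1$, vanishes unless $\nu'>\nu/8$ or $\mu/8\leq\nu\leq8\mu$. At most $C\log\ell$ pairs contribute. Hence \eqref{e:block} gives
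\[
\delta_*\leq C(\eta+\delta^3+\delta_*^2\log\ell).
\]
By \eqref{e:crude} and the hypothesis, $\delta_*\log\ell\leq C\eps_1$. For small $\eps_1$ we may absorb the last term, and
\begin{equation}\label{e:low}
\|\qlo\|\leq C(\eta+\delta^3)\log\ell.
\end{equation}

\emph{Frequencies near $-2$.} Here we use that $W$ is real, in place of \eqref{e:q}. Since $qf$ is real,
\[
q=e^{-2ix}U\bar q,\qquad U:=e^{2ix}\bar f/f,\qquad |U|=1,\qquad U_x=(\bar q-q)U.
\]
Thus $\qres=e^{-2ix}\chi(D)(U\bar q)$. The kernel of $\chi(D)$ is a real Schwartz function, so
\[
\|\chi(D)(U\bar q)-U\overline{\qlo}\|\leq C\|U_x\|\,\|q\|\leq C\delta^2.
\]
By Bernstein's inequality,
\begin{equation}\label{e:res}
\|\qres\|+\|\partial_x\qres\|\leq C(\|\qlo\|+\delta^2).
\end{equation}

Combining \eqref{e:crude}, \eqref{e:low} and \eqref{e:res}, we get
\[
\delta\leq C\eta\log\ell+C(\delta+\delta^2\log\ell)\,\delta.
\]
Since $\delta^2\log\ell\leq C\eps_1$, the last term is absorbed when $\eps_1$ is small.
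\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Let $\eps=C_1\eta\log\ell=C_1c_0(\log\ell)^{-1/2}$. Choose the absolute constant $c_0$ so small that
\[
\eta+2\eps\leq\eps_0\quad\text{and}\quad(\eta+4\eps^2)\log\ell\leq\eps_1.
\]
Both propositions then apply to any frame with $[Z]\leq2\eps$, and such a frame satisfies $[Z]\leq\eps$.

\paragraph{Step 1:}
We show that \eqref{e:linear} has a frame with $[Z]\leq\eps$. For $s\in[0,1]$, replace $a_j$ by $sa_j$ and write $\cZ_s$ for the corresponding space. Let $I$ be the set of $s$ for which $\cZ_s$ contains such a frame. We know that $0\in I$.

\emph{The set $I$ is open.} Let $s\in I$, with frame $Z$. We claim that $\cZ_s=\mathbb CZ$. Take $Y\in\cZ_s$ and let $w$ be its real or imaginary part, which is $4\ell$-periodic. As $t\to\pm\infty$, \eqref{e:ends} gives
\[
e^{2t}\omega\to|c_\pm|^2>0,\qquad \beta\to0,\qquad\gamma\to1,
\]
and $e^tw$ tends to an element of the kernel of $\partial_x^2+1$. Hence $\cE_t(w)\to0$ in both limits, and \eqref{e:energy} forces $\cR w=0$. So $Y(\cdot,0)$ is a combination of $Z(\cdot,0)$ and $\bar Z(\cdot,0)$. The condition $Y(x+\ell,0)=iY(x,0)$ excludes the latter, which proves the claim.

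The matrix defining $\cZ_s$ therefore has full rank. It depends continuously on $s$, so there are $Z_{s'}\in\cZ_{s'}$ with $Z_{s'}(\cdot,0)\to Z(\cdot,0)$ as $s'\to s$. Then $e^tZ_{s'}\to e^tZ$ in every Sobolev norm, uniformly for $t\in[0,T]$. The convergence is in fact uniform for $t\in\R$, because the Fourier coefficients of the difference do not grow as $t$ moves away from $[0,T]$. Also, $e^{2t}\omega$ has a positive lower bound on $\R^2$. It follows that, for $s'$ near $s$, the Wronskian of $Z_{s'}$ is positive and $[Z_{s'}]\leq2\eps$. Condition \eqref{e:phase} persists, since the increment of the phase lies in $\ell+2\pi\mathbb Z$. By Proposition \ref{p:apriori}, $s'\in I$.

\emph{The set $I$ is closed.} We first show that a frame with $[Z]\leq1$ satisfies
\begin{equation}\label{e:nondeg}
\omega\geq e^{-\ell}|Z|^2.
\end{equation}
Write $f_\lambda$ for the function $f$ in \eqref{e:f}. At a fixed point, the real-linear map $\lambda\mapsto f_\lambda$ has singular values $s_1\geq s_2$ with $s_1s_2=\omega$ and $s_1\geq|Z|$. Choose $|\lambda|=1$ with $|f_\lambda|=s_2$; then $|f_{i\lambda}|=s_1$. We have $f_{i\lambda}(x,t)=f_\lambda(x+\ell,t)$ and $|\partial_x\log|f_\lambda||\leq|q|\leq1$. Hence $s_1\leq e^\ell s_2$, which gives \eqref{e:nondeg}.

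Now take parameters in $I$ converging to $s$, and normalize their frames by $\max|Z(\cdot,0)|=1$. These initial values lie in a finite-dimensional space. A subsequence of the frames therefore converges, with all $x$-derivatives and locally uniformly in time, to an element of $\cZ_s$. By \eqref{e:nondeg} and \eqref{e:sigma}, all the Wronskians are at least $e^{-3\ell-3|t|}$. So the limit is a frame of size at most $\eps$, and $s\in I$.

We conclude that $1\in I$.

\paragraph{Step 2:}
From now on $\|\cdot\|$ is the $H^1$ norm on a period $\ell$, and $K$ denotes constants that depend only on $n$. We claim that every real $\ell$-periodic solution of \eqref{e:linear} on $[0,T]$ satisfies
\begin{align}
\|w(T)\|&\leq K\|Pw(T)\| &&\text{if $P^\perp w(0)=0$},\label{e:cone}\\
\|w(t)\|&\leq Ke^{-t/2}\|P^\perp w(0)\|\quad\text{for $0\leq t\leq T$} &&\text{if $Pw(T)=0$}.\label{e:squeeze}
\end{align}

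Use the frame from Step 1. At each time, the monodromy matrix $\mathsf M$ of $\cR$ over one period has eigenvalues $\pm i$, so $(I-\mathsf M)^{-1}=\frac12(I+\mathsf M)$. The coefficients of $\cR$ and their first derivatives are bounded by $2$. Variation of constants then gives $\|w\|_{H^3}\leq K\|\cR w\|$ for periodic $w$. By Proposition \ref{p:energy},
\begin{equation}\label{e:strict}
\frac{d}{dt}\cE_t(w)\leq-K^{-1}\sigma\|w\|_{H^3}^2.
\end{equation}
Moreover, the bilinear form associated with $\cE_t$ is bounded on $H^1$ by $K\sigma(t)$.

Modes in the range of $P$ have $|\xi|<1$, and those in the range of $P^\perp$ have $|\xi|>1$. For $p=Pp$, consider the solution $e^{-t\partial_x^4}p$ for $t\leq0$. Its energy tends to zero as $t\to-\infty$, by \eqref{e:ends}. Integrate \eqref{e:strict} over $(-\infty,0]$ and keep only the dissipation on $[-1,0]$. This gives
\[
\cE_0(p)\leq-K^{-1}\sigma(0)\|p\|^2.
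\]
For smooth $r=P^\perp r$, consider likewise $e^{-(t-T)\partial_x^4}r$ for $t\geq T$, whose energy tends to zero as $t\to\infty$. Since $\int_0^1\xi^6e^{-2\xi^4t}dt\geq c\xi^2$ for $|\xi|>1$,
\[
\cE_T(r)\geq K^{-1}\sigma(T)\|r\|^2.
\]
Estimating the cross terms by Young's inequality, we find for all smooth $\ell$-periodic $w$ that
\begin{align*}
\cE_0(w)&\leq\sigma(0)\big(K\|P^\perp w\|^2-K^{-1}\|w\|^2\big),\\
\cE_T(w)&\geq\sigma(T)\big(K^{-1}\|w\|^2-K\|Pw\|^2\big).
\end{align*}
Integration of \eqref{e:strict} over $[0,T]$ now yields
\begin{multline*}
\sigma(0)\|w(0)\|^2+\sigma(T)\|w(T)\|^2+\int_0^T\sigma\|w\|_{H^3}^2\,dt\\
\leq K\big(\sigma(0)\|P^\perp w(0)\|^2+\sigma(T)\|Pw(T)\|^2\big).
\end{multline*}
This contains \eqref{e:cone}. By \eqref{e:linear} and \eqref{e:sigma}, $\frac{d}{dt}(\sigma\|w\|^2)\leq C\sigma\|w\|_{H^3}^2$. So the right side also bounds $\sigma(t)\|w(t)\|^2$ on $[0,T]$. Since $\sigma(t)\geq e^t\sigma(0)$, we obtain \eqref{e:squeeze}.

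Estimate \eqref{e:squeeze} also holds for the difference of two solutions of \eqref{e:general} with $H^1$ data. To see this, apply it on $[t_0,T]$ and let $t_0\downarrow0$.

\paragraph{Step 3:}
Since $F$ is bounded, Duhamel's formula has two consequences. First, there is $R$ such that $\|P^\perp\Phi_tp\|_{H^{7/2}}\leq R$ for all $p\in PH^1$ and $t\geq0$. Second, let $\Gamma_0:PH^1\to P^\perp H^1$ be continuous. Then $p\mapsto P\Phi_t(p+\Gamma_0(p))$ is a bounded continuous perturbation of the invertible map $e^{-t\partial_x^4}$ on $PH^1$. By Brouwer's theorem, it is onto.

Taking $\Gamma_0=0$ and using \eqref{e:cone}, we see that $\Phi_T(PH^1)$ is the graph of a $K$-Lipschitz map $\Gamma_T$, defined on all of $PH^1$ and bounded by $R$ in $H^{7/2}$. Let $h$ be any solution. Compare it with a solution that starts in $PH^1$ and has the same low modes at time $T$. By \eqref{e:squeeze},
\begin{equation}\label{e:attract}
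\|P^\perp h(T)-\Gamma_T(Ph(T))\|\leq Ke^{-T/2}\|P^\perp h(0)\|.
\end{equation}
Letting $h(0)$ range over the graph of $\Gamma_s$ gives $\sup\|\Gamma_{T+s}-\Gamma_T\|\leq KRe^{-T/2}$. Thus $\Gamma_T$ converges uniformly to a $K$-Lipschitz map $\Gamma$, bounded by $R$ in $H^{7/2}$.

The map $\Phi_t$ sends the graph of $\Gamma_T$ to that of $\Gamma_{T+t}$. In the limit, $\Phi_t\cG\subset\cG$. Equality follows from the surjectivity above with $\Gamma_0=\Gamma$, and this proves (i). For (ii), apply \eqref{e:attract} on $[t-T,t]$ and let $T\to\infty$.

For (iii), let $h(t)=\Phi_th_0$. By (i), for each $T$ there is a solution $h^T$ in $\cG$ with $Ph^T(T)=Ph(T)$. By \eqref{e:squeeze},
\[
\|h(t)-h^T(t)\|\leq K(\|h_0\|+R)e^{-t/2}\quad\text{for $0\leq t\leq T$}.
\]
In particular, $h^T(0)$ stays in a compact subset of $\cG$. Any limit point $\tilde h_0$ as $T\to\infty$ satisfies (iii), once the rescaling is undone.

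Finally, if $F$ does not depend on $z_0$, then $\Phi_t$ commutes with the addition of constants. So each $\Gamma_T$ is independent of the mean, and the same holds for $\Gamma$.
\end{proof}

\section{Dimension \texorpdfstring{$O(L\log L)$}{O(L log L)} for the Kuramoto--Sivashinsky equation}\label{s:KS}

We now return to \eqref{e:KS} and deduce \eqref{e:main} from Theorem \ref{t:general}.

\begin{theorem}[Inertial manifold for the KS equation]\label{t:KS}
There is an absolute constant $C_*$ with the following property. Let $L\geq2\pi$, let $n\geq C_*L\log L$ be an integer, and set $k=2\pi(n+\frac14)/L$. Then \eqref{e:KS} and \eqref{e:BC} have an inertial manifold $\cM$ of dimension $2n$. It is a Lipschitz graph in $L^2$ over an open set of mean-zero trigonometric polynomials of degree at most $n$. For every solution $u$ there is a solution $\tilde u$ in $\cM$, defined for all large $t$, such that
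\[
\|u(t)-\tilde u(t)\|_{L^2}=O(e^{-k^4t/2})\quad\text{as $t\to\infty$}.
\]
\end{theorem}

\begin{remark*}
For the smallest admissible $n$, the spectral gap at the cut is $O((\log L)^3/L)$. The Lipschitz constant of the graph is allowed to depend on $n$ and $L$.
\end{remark*}

We shall truncate the nonlinearity outside the range of values taken on $\cA$. Condition \eqref{e:condition} then calls for a bound on the amplitude. The absorbing balls cited in Section \ref{sec:intro} only give powers of $L$, so we include a proof of the following auxiliary estimate. We do not try to optimize its exponent.

\begin{proposition}[Amplitude]\label{p:amplitude}
For $L\geq2\pi$, we have $M:=\max_{u\in\cA}\|u\|_{L^\infty}\leq C(\log L)^{3/2}$.
\end{proposition}

We compare $u$ with translates of a compression wave, using an energy weighted by the primitive of the perturbation. The weight turns the nonlinearity into a quartic term of favorable sign. This shows that $h$ nearly obeys the Hopf--Lax formula, and a sum over dyadic time scales then bounds its slope. The quartic term is the one by which De Lellis, Otto and Westdickenberg \cite{DOW} pass from a single entropy inequality to viscosity solutions. The comparison of \eqref{e:KS} with the inviscid Burgers equation goes back to \cite{GO}. For logarithmic bounds on velocities in forced Hamilton--Jacobi equations, see \cite{KKS}.

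\begin{proof}
We may assume that $M\geq1$. Take a complete orbit in $\cA$ on which the maximum is attained. Divide $u$ by $M$, rescale $(x,t)$ to $(M^{1/3}x,M^{4/3}t)$, and translate. We obtain $u=h_x$, defined for all $t\in\R$, where $h$ has period $L'=M^{1/3}L$ and
\begin{equation}\label{e:scaled}
h_t+\tfrac12h_x^2+\kappa h_{xx}+h_{xxxx}=0,\qquad \kappa=M^{-2/3}\leq1.
\end{equation}
Moreover $|u|\leq1=|u(0,0)|$, and we may take $h(0,0)=0$. Parabolic smoothing over unit time intervals bounds the first three $x$-derivatives of $u$ by $C$. In particular, $|h_t|\leq C$.

\paragraph{Weighted energy.}
For $z,T\in\R$, the function $\phi=-(x-z)/(T-t)$ solves the same equation as $u$ for $t<T$. Given $0<\theta\leq1$, set
\[
W=h+\frac{(x-z)^2}{2(T-t)},\qquad w=W_x=u-\phi,\qquad \rho=e^{-\theta W},\qquad E(t)=\int_\R\rho w^2\,dx.
\]
The Gaussian decay of $\rho$ justifies the integrations by parts below. We claim that there is an absolute constant $\theta_0\in(0,1)$ such that, for $\theta\leq\theta_0$,
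\begin{equation}\label{e:monotone}
(T-t)\,e^{-\kappa^2t}E(t)\quad\text{is non-increasing for $t\leq T-1/\theta$}.
\end{equation}

By \eqref{e:scaled},
\[
-W_t=\phi w+\tfrac12w^2+w_{xxx}+\kappa w_x-\frac{\kappa}{T-t}.
\]
An integration by parts gives $\frac12E'=-\int\rho JW_t$, where $J=w_x-\frac\theta2w^2$. We use the identities $\rho Jw=\frac12(\rho w^2)_x$ and $\int\rho w^jw_x=\frac{\theta}{j+1}\int\rho w^{j+2}$ to compute
\begin{gather*}
\int\rho J\phi w=\frac{E}{2(T-t)},\qquad \frac12\int\rho Jw^2=-\frac\theta{12}\int\rho w^4,\qquad \int\rho J=\frac\theta2E\geq0,\\
\int\rho Jw_x=-\int\rho ww_{xx}+\frac{\theta^2}6\int\rho w^4,\\
\int\rho Jw_{xxx}=-\int\rho w_{xx}\Big(w_{xx}-2\theta ww_x+\frac{\theta^2}2w^3\Big).
\end{gather*}
Furthermore,
\[
\theta^2\int\rho w^2w_x^2=-\frac{\theta^2}3\int\rho w^3w_{xx}+\frac{\theta^4}{15}\int\rho w^6.
\]
Young's inequality therefore gives $\int\rho Jw_{xxx}\leq-\frac12\int\rho w_{xx}^2+C\theta^4\int\rho w^6$. Adding the terms, we obtain
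\begin{equation}\label{e:Eprime}
E'\leq\Big(\frac1{T-t}+\kappa^2\Big)E-\Big(\frac\theta6-\frac{\theta^2}3\Big)\int\rho w^4+C\theta^4\int\rho w^6.
\end{equation}

Suppose that $\theta(T-t)\geq1$. Where $|\phi|\geq2$, the function $w$ has the sign of $x-z$ and $|w|\geq1$. On each of these two half-lines, $\log\rho$ thus has slope at most $-1$ as a function of $|\phi|$. Consequently,
\[
\int_{|\phi|\geq2}\rho\,(1+|\phi|)^6\leq C\int_{2\leq|\phi|\leq3}\rho .
\]
Since $|w|\leq1+|\phi|$, it follows that
\begin{equation}\label{e:tails}
\int\rho w^6\leq C\int\rho w^4\quad\text{and}\quad E\leq C(T-t)\max_x\rho.
\end{equation}
The first inequality and \eqref{e:Eprime} prove \eqref{e:monotone}.

\paragraph{Comparison with the Hopf--Lax formula.}
Let $S_\tau g(z)=\min_x\big(g(x)+(x-z)^2/(2\tau)\big)$. We claim that
\begin{equation}\label{e:HL}
\|h(T)-S_\tau h(T-\tau)\|_{L^\infty}\leq C(1+\tau^{1/7}+\kappa^2\tau)\quad\text{for all $T\in\R$ and $\tau>0$}.
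\end{equation}
For $\tau\leq1/\theta_0$ this follows from the bounds on $h_x$ and $h_t$. So let $\tau>1/\theta_0$.

Take $\theta=\theta_0$. At $t=T-1/\theta_0$ we have $W\leq h(z,T)+C$ and $|w|\geq1$ on the set $2\leq|\phi|\leq3$. Hence $E\geq ce^{-\theta_0h(z,T)}$ at that time. At $t=T-\tau$, \eqref{e:tails} gives $E\leq C\tau e^{-\theta_0S_\tau h(T-\tau)(z)}$. By \eqref{e:monotone},
\[
h(z,T)\geq S_\tau h(T-\tau)(z)-C(1+\log\tau+\kappa^2\tau).
\]

For the other direction, let $\langle\cdot\rangle$ denote convolution in $x$ with $\zeta(x)=(\pi r)^{-1}\sech(x/r)$, where $r\geq1$. Put $V=\langle u^2\rangle-\langle u\rangle^2$. The kernel $\zeta'''+\kappa\zeta'$ has integral zero and is bounded by $C(r^{-3}+\kappa)\zeta$. By the Cauchy--Schwarz inequality,
\[
|\langle u_{xxx}+\kappa u_x\rangle|\leq C(r^{-3}+\kappa)\sqrt V.
\]
Thus \eqref{e:scaled} implies
\begin{equation}\label{e:sub}
\langle h\rangle_t+\tfrac12\langle u\rangle^2+\tfrac14V\leq C(r^{-6}+\kappa^2).
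\end{equation}
Along a line with speed $b$, the function $\langle h\rangle$ therefore grows at a rate of at most $\frac12b^2+C(r^{-6}+\kappa^2)$. Since $|h-\langle h\rangle|\leq Cr$,
\[
h(T)\leq S_\tau h(T-\tau)+C(r+\tau r^{-6}+\kappa^2\tau).
\]
The choice $r=\tau^{1/7}$ completes the proof of \eqref{e:HL}.

\paragraph{Summation over scales.}
Let $\Lambda(\tau)$ be the supremum over $t$ of the Lipschitz constant of $S_\tau h(t)$. A minimizer in the definition of $S_\tau h(t)(z)$ lies within one period of $z$, so $\Lambda(\tau)\leq L'/\tau$.

Let $\tau\geq1$. By \eqref{e:HL}, the function $g=S_\tau h(t-\tau)$ differs from $S_{2\tau}h(t-2\tau)$ by at most $\Delta:=C(\tau^{1/7}+\kappa^2\tau)$. At a point where $g$ is differentiable, semiconcavity gives
\[
-\Lambda(2\tau)|y|-2\Delta\leq g(x+y)-g(x)\leq g'(x)y+\frac{y^2}{2\tau}.
\]
Choose $|y|=2\sqrt{\Delta\tau}$, with sign opposite to that of $g'(x)$. We get
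\[
\Lambda(\tau)\leq\Lambda(2\tau)+C(\tau^{-3/7}+\kappa).
\]
Iterating this $\lceil\log_2L'\rceil$ times yields
\begin{equation}\label{e:Lip}
\Lambda(\tau)\leq C(\tau^{-3/7}+\kappa\log L')\quad\text{for $\tau\geq1$}.
\end{equation}

\paragraph{Return to the amplitude.}
Now fix $\tau=(\kappa\log L')^{-2}$. We show that $\tau\leq C$, and for this we may assume that $\tau\geq\theta_0^{-7}$. Note that $\kappa^2\tau\leq1$.

By \eqref{e:HL} and \eqref{e:Lip}, at each time $h$ is within $C\tau^{1/7}$ of a function with Lipschitz constant $C\tau^{-3/7}$. Hence $|S_sh-h|\leq C\tau^{1/7}$ for $0<s\leq\tau$. Using \eqref{e:HL} once more, together with $h(0,0)=0$, we find
\[
|h(x,t)|\leq C\tau^{1/7}(1+|x|/r)\quad\text{for $-\tau\leq t\leq0$},\qquad r:=\tau^{4/7}.
\]
Integrating \eqref{e:sub} at $x=0$, with this value of $r$, gives
\[
\int_{-\tau}^0\langle u^2\rangle(0,t)\,dt\leq C\tau^{1/7}.
\]

Take $\theta=\tau^{-1/7}$, $z=0$ and $T=\tau$ in the weighted energy. For $-\tau\leq t\leq0$,
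\[
\theta W\geq\frac{x^2}{4r^2}-C\Big(1+\frac{|x|}r\Big),\qquad\text{so that}\qquad \rho\leq C\sech(x/r).
\]
Therefore $E(t)\leq Cr\langle u^2\rangle(0,t)+Cr^3/\tau^2$. By \eqref{e:monotone},
\[
E(0)\leq\frac C\tau\int_{-\tau}^0E(t)\,dt\leq C\tau^{-2/7}.
\]
On the other hand, $E(0)\geq c$, because $|u(0,0)|=1$, $|u_x|\leq C$ and $W(0,0)=0$. Thus $\tau\leq C$. This says that $M^{2/3}\leq C\log(M^{1/3}L)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:KS}]
Let $M'=\max_{u\in\cA}\|u_x\|_{L^\infty}$. Choose $F_1,F_2\in C_c^\infty(\R)$ such that
\begin{align*}
F_1(s)&=\tfrac12s^2\quad\text{for $|s|\leq M+1$}, & |F_1'|&\leq C(M+1),\\
F_2(s)&=s\quad\text{for $|s|\leq M'+1$}, & |F_2'|&\leq1.
\end{align*}
Then $F=F_1(z_1)+F_2(z_2)$ satisfies Hypothesis \ref{hyp:1} with $M_0=M_3=0$ and $M_2=1$. By Proposition \ref{p:amplitude}, $M_1\leq C(\log L)^{3/2}$. Condition \eqref{e:condition} thus holds if
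\[
\big(C(\log L)^{3/2}k^{-3}+k^{-2}\big)(\log(kL))^{3/2}\leq c_0.
\]
The left side decreases in $k$ for $k\geq1$. At $k=C_*\log L$ it is at most $CC_*^{-2}(2+\log C_*)^{3/2}$. Our $k$ exceeds $C_*\log L$, so \eqref{e:condition} holds when $C_*$ is a large absolute constant.

Let $\cG$ be given by Theorem \ref{t:general}. Since $\Gamma$ does not depend on the mean, $\cG':=\partial_x\cG$ is a Lipschitz graph in $L^2$ over the $2n$-dimensional space of mean-zero trigonometric polynomials of degree at most $n$. The map defining it is bounded in $H^{5/2}$. By interpolation, it is continuous into $H^2$.

Let $\mathcal U$ be the set of mean-zero $u_0\in H^2$ for which the solution of \eqref{e:KS} satisfies
\begin{equation}\label{e:inside}
\|u(t)\|_{L^\infty}<M+1\quad\text{and}\quad\|u_x(t)\|_{L^\infty}<M'+1
\end{equation}
for all $t\geq0$. This set is positively invariant and contains $\cA$. Since $\cA$ attracts bounded sets in $H^2$, every solution enters $\mathcal U$. The same fact, together with continuous dependence on finite time intervals, shows that $\mathcal U$ is open in $H^2$.

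Define $\cM=\cG'\cap\mathcal U$. It is the part of $\cG'$ over an open set. Under \eqref{e:inside}, equation \eqref{e:general} coincides with the equation for the height. So $\cM$ is positively invariant for \eqref{e:KS} by (i), and it contains $\cA$ by (ii).

Finally, let $u$ be any solution of \eqref{e:KS} and \eqref{e:BC}. Once $u$ has entered $\mathcal U$, its height solves \eqref{e:general}. By (iii), there is a solution $\tilde h$ of \eqref{e:general} in $\cG$ such that $\tilde u=\tilde h_x$ satisfies $\|u-\tilde u\|_{L^2}=O(e^{-k^4t/2})$. Both $u$ and $\tilde u$ are bounded in $H^{5/2}$ for large $t$, so $u-\tilde u\to0$ in $H^2$. Hence $\tilde u$ approaches $\cA$ in $H^2$ and satisfies \eqref{e:inside} from some time on. From that time it solves \eqref{e:KS} and lies in $\cM$.
\end{proof}

\section{Concluding remarks}

We have shown that the lowest dimension of an inertial manifold for the KS equation lies between $L/\pi-2$ and $CL\log L$. The logarithm has two sources. Proposition \ref{p:amplitude} contributes $(\log L)^{1/2}$ to the wave number $k$, and the summation over dyadic frequencies in Proposition \ref{p:apriori} contributes another $(\log L)^{1/2}$. Even an amplitude bound independent of $L$ would therefore give only $O(L\sqrt{\log L})$ by our argument. Whether $d(L)=O(L)$ remains open.

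Our bound on the Lipschitz constant of the manifold is exponential in $n$, because the weight $1/\omega$ may vary that much over a period. We do not know whether a polynomial bound holds in a comparable dimension. The proof also uses that the equation is real and scalar, through \eqref{e:modulation} and \eqref{e:res}. It does not apply to systems, for which obstructions are already known at second order \cite{KZ}.

\end{document}
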